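\documentclass[a4paper,12pt]{amsart}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}\newcommand{\bk}{\Bbbk}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\cB}{\mathcal B}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fs}{\mathfrak s}
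\newcommand{\op}{\mathrm{op}}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\mf}{mf}\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\HH}{HH}\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\HF}{HF}\DeclareMathOperator{\HW}{HW}

\title{Milnor fibers without Landau--Ginzburg mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that homological mirror symmetry does not extend to all Milnor fibers.
In every sufficiently large dimension, there is an isolated hypersurface singularity
such that the wrapped Fukaya category of its Milnor fiber is not the category of
matrix factorizations of any Landau--Ginzburg model.
The proof rests on a Torelli-type theorem: the Fukaya--Seidel category of an
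arbitrary isolated hypersurface singularity can be recovered from the wrapped Fukaya
category of the Milnor fiber of a high stabilization.
We also show that this wrapped Fukaya category changes under Galois conjugation,
so that no algebraic rule produces a mirror, even a twisted or noncommutative one,
for every singularity.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a complex polynomial in $N$ variables which vanishes at the origin and has
an isolated critical point there. Its \emph{$r$-fold stabilization} is
\begin{align}
 f_r = f(x_1,\ldots,x_N)+y_1^2+\cdots+y_r^2 .
\end{align}
The Milnor fiber of $f_r$ is a Liouville domain of complex dimension $n=N+r-1$,
whose completion will be denoted by $M_r(f)$.
We write $\cW(M_r(f))$ for its wrapped Fukaya category, and $\cF(f)$ for the
Fukaya--Seidel category of a Morsification of $f$.
These categories are taken to be $\bZ$-graded, $\bC$-linear, pretriangulated and
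idempotent-complete, and $\simeq$ stands for a $\bC$-linear quasi-equivalence.

A \emph{Landau--Ginzburg model} $(\cX,w)$ consists of a stack $\cX=[X/G]$, where $G$
is a linear algebraic group acting on a smooth quasi-projective variety $X$, and a
section $w$ of a line bundle on $\cX$.
Homological mirror symmetry for a Milnor fiber asks for a model whose idempotent-complete
category $\mf(\cX,w)$ of matrix factorizations satisfies
\begin{align} \label{eq:hms}
 \cW(M_r(f))\simeq \mf(\cX,w).
\end{align}
For invertible polynomials, Lekili and Ueda \cite{LU18} proposed such a model in terms
of the Berglund--H\"ubsch transpose. They proved their conjecture for simple
singularities in dimensions greater than one \cite{LU21}.
Curve singularities are treated in \cite{Hab,CCJ}, and Gammage \cite{Gam} proved a
$\bZ/2\bZ$-graded version for general invertible polynomials.
Mirrors are also known for some singularities that are not weighted homogeneous, such
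as hypersurface cusps \cite{Kea}.
These results lead one to ask whether every Milnor fiber has a mirror.
Our main result is that this is not so.

\begin{theorem} \label{th:main}
There is a polynomial $f\in\Qbar[x_1,\ldots,x_5]$ with an isolated critical point at
the origin such that, for every sufficiently large $r$, no Landau--Ginzburg model
satisfies \eqref{eq:hms}.
The category $\cF(f)$ is not of the form $\mf(\cX,w)$ either.
\end{theorem}

No restriction is placed on the dimension of $\cX$, on the group $G$, or on the
singularities of $w$.

The proof has three steps.
The first is the elementary quasi-equivalence
\begin{align} \label{eq:selfdual}
 \mf(\cX,w)^{\op}\simeq\mf(\cX,w),
\end{align}
which reduces the problem to distinguishing a Fukaya category from its opposite.
The intersection form of a Milnor fiber cannot do this, since it is symmetric or
skew-symmetric. The Seifert form can, but it belongs to the function rather than to
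its fiber. The second step bridges this gap, for singularities of any corank and
modality.

\begin{theorem} \label{th:torelli}
Let $f$ and $f'$ be isolated hypersurface singularities in $N$ variables.
For every sufficiently large $r$, one has the implications
\begin{align*}
 \cW(M_r(f))\simeq\cW(M_r(f')) \ &\Longrightarrow\ \cF(f)\simeq\cF(f'),\\
 \cW(M_r(f))^{\op}\simeq\cW(M_r(f')) \ &\Longrightarrow\ \cF(f)^{\op}\simeq\cF(f').
\end{align*}
\end{theorem}

The Euler form of $\cF(f)$ is the Seifert form of $f$, which determines the embedded
topological type when $N\ge4$ \cite{Dur}. So the symplectic manifold $M_r(f)$
remembers the embedded topological type of $f$ for $N\ge 4$ and $r\gg0$.

The third step is the construction of a singularity whose integral monodromy records a
prescribed ideal class of a cyclotomic field. Passing to the opposite category
replaces this class by its complex conjugate.

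Theorem \ref{th:main} concerns mirrors as defined above. It leaves open the existence
of a mirror which is noncommutative, or which is twisted by a Brauer class of order
greater than two. However, such mirrors cannot be produced from the equation of the
singularity by any algebraic procedure, as the next result shows.

\begin{theorem} \label{th:galois}
For any $t\ge1$, there are an isolated singularity $f\in\Qbar[x_1,\ldots,x_5]$ and
$\sigma_1,\ldots,\sigma_t\in\Gal(\Qbar/\bQ^{\mathrm{ab}})$ such that the categories
$\cW(M_r(f^{\sigma_i}))$ are pairwise inequivalent for every sufficiently large $r$.
\end{theorem}

\begin{corollary} \label{cr:recipe}
Suppose that a dg category $\cB(F)$ over $\bC$ is assigned to each polynomial $F$ with
an isolated critical point at the origin, in such a way that
$\cB(F^\sigma)\simeq\cB(F)^\sigma$ for every automorphism $\sigma$ of $\bC$ fixing all
roots of unity. Then $\cB(F)\not\simeq\cW(M_0(F))$ for some $F$.
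\end{corollary}

We use several ideas from earlier work.
Koszul duality between compact and wrapped Fukaya categories is studied in
\cite{EL,Li,LU21}. The weight grading below is the one suggested by the description of
$\cW$ as a Calabi--Yau completion in \cite[Section 3]{LU21}, although we do not need
that description. Such gradings and the associated $q$-intersection numbers go back to
\cite{SS,Sei15}, the fact that rigid objects can be graded is in \cite{Sei12}, and
Proposition \ref{pr:qgr} follows the pattern of \cite{Orl,Min}.
The point we add is that the weight grading is unique, because of a bound on the first
symplectic cohomology.
The abelian varieties in Section \ref{sc:proofs} are those of Serre \cite{Ser}, and
the use of ideal classes of permutation modules is due to Swan \cite{Swa}.
See \cite{Shi} for other non-homeomorphic conjugate varieties, and
\cite[Section 8]{Art} for singularities that are not $\mu$-constant equivalent to
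their complex conjugates.

In Section \ref{sc:algebra}, we prove a uniqueness result for gradings on a class of
dg algebras. In Section \ref{sc:wrap}, we show that the wrapped Fukaya category of a
highly stabilized singularity is described by an algebra in this class, and deduce
Theorem \ref{th:torelli}. The singularities are constructed in Section
\ref{sc:ideal}. Theorems \ref{th:main} and \ref{th:galois} are proved in Section
\ref{sc:proofs}.

\section{Weight gradings on dg quiver algebras} \label{sc:algebra}

Set $\bk=\bC e_1\oplus\cdots\oplus\bC e_\mu$ with $\mu\ge1$.
A \emph{minimal algebra} is a dg algebra $R=(T_\bk V,d)$, where $V$ is a
$\bk$-bimodule in degrees $\le-1$ and $dV$ is contained in the span of paths of length
at least two. Homogeneous elements of $V$ are called arrows.
A dg algebra over $\bk$ with $H^{>0}=0$ and $H^0=\bk$ is quasi-isomorphic to a minimal
algebra, which is unique up to isomorphism. The usual inductive construction of this
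minimal model respects any additional grading.

Let $P_j=e_jR$, and let $\bk_j$ be the corresponding simple right module.
The minimal resolution of $\bk_j$ is built from $P_j$ and one shifted copy of $P_l$
for each element of a basis of $e_jVe_l$, so that
\begin{align} \label{eq:ext}
 \Ext_R^*(\bk_j,\bk_l)\cong\bC^{\delta_{jl}}\oplus(e_jVe_l)^\vee[-1].
\end{align}

\begin{definition}
A minimal algebra with $\dim V<\infty$ is \emph{admissible of dimension $n$} if the
following hold.
\begin{enumerate}
\item Each $e_jVe_j$ is one-dimensional. The differential preserves the \emph{weight}
grading in which $e_jVe_l$ has weight $0$ for $j<l$ and weight $1$ for $j\ge l$.
\item $\dim\Ext^d_R(\bk_j,\bk_l)=\dim\Ext^{n-d}_R(\bk_l,\bk_j)$ for all $d$, $j$, $l$.
\item $\Ext^*_R(\bk_j,P_i)$ has total dimension $\delta_{ij}$.
\end{enumerate}
\end{definition}

An admissible algebra is finite-dimensional in each degree, and also in each weight.
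Its part of weight zero is denoted by $R_0$.
The opposite algebra is admissible after reversing the numbering of the vertices.
Indeed, by (3), the duality $\mathbf{R}\!\Hom_R(-,R)$ takes simple modules to shifts of
simple modules, which gives (3) for $R^\op$.

Let $P_j\langle w\rangle$ be the module $P_j$ with its generator placed in weight $w$.
Let $\cG(R)$ be the thick subcategory generated by all $P_j\langle w\rangle$ in the
derived category of weight-graded dg modules. For $X,Y\in\cG(R)$, put
\begin{align}
 \chi_q(X,Y)=\sum_{d,w}(-1)^dq^w\dim\Ext_R^d(X,Y)_w\in\bZ(\!(q)\!),
 \qquad h_{ij}=\chi_q(P_i,P_j).
\end{align}
Let $[X]\in\bZ[q^{\pm1}]^\mu$ be the column vector counting the generators of a finite
resolution of $X$, with signs and weights. Then $\chi_q(X,Y)=[X]^\dagger h\,[Y]$, where
$B^\dagger(q)=B(q^{-1})^{T}$.

Let $L$ be the upper unitriangular matrix with $L_{jl}=\chi(\Ext_R^*(\bk_j,\bk_l))$ for
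$j<l$. By (1) and (2), the matrix with columns $[\bk_j]$ is $L^T+(-1)^nqL$.
Since $\chi_q(P_i,\bk_j)=\delta_{ij}$, it follows that
\begin{align} \label{eq:hilbert}
 h^{-1}=L^T+(-1)^nqL,\qquad \det h^{-1}=1+\cdots\pm q^\mu,\qquad
 \chi_q(\bk_j,P_i)=(-1)^nq^{-1}\delta_{ij}.
\end{align}
In particular, the entries of $h$ are not all polynomials, so infinitely many weights
occur in $H^*(R)$.

Let $\cT(R)\subset\cG(R)$ consist of the modules with finite-dimensional total
cohomology.

\begin{proposition} \label{pr:qgr}
If $R$ is admissible, then the idempotent completion of $\cG(R)/\cT(R)$ is
quasi-equivalent to $\perf R_0$.
\end{proposition}

\begin{proof}
The objects $P_1,\ldots,P_\mu$ generate a copy of $\perf R_0$ in $\cG(R)$.
The resolution of $\bk_j$ involves $P_j$ and $P_j\langle1\rangle$ once each, and
otherwise only $P_l$ with $l>j$ and $P_l\langle1\rangle$ with $l<j$.
Since $\bk_j$ vanishes in the quotient, ascending and descending induction on $j$ show
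that $\{P_j\}_j$ and $\{P_j\langle1\rangle\}_j$ generate the same thick subcategory
there. The same holds after any shift of weights. Hence the $P_j$ split-generate the
quotient.

Any morphism from a shift of $P_i$ to $F\in\cT(R)$ factors through the submodule
$F_{\ge0}$ of non-negative weights. This submodule is an iterated extension of shifts
of $\bk_j\langle w\rangle$ with $w\ge0$.
By (3) and the last formula in \eqref{eq:hilbert}, a weight-preserving morphism from a
shift of $\bk_j\langle w\rangle$ to $P_l$ can be non-zero only if $w=-1$.
Thus $F_{\ge0}$ is left orthogonal to all shifts of the $P_l$.
By the calculus of fractions, the morphisms between shifts of the $P_i$ are unchanged
in the quotient.
\end{proof}

\begin{proposition} \label{pr:rigid}
Let $R$ and $R'$ be admissible algebras with $\dim\HH^1(R')\le1$.
If $\perf R\simeq\perf R'$, then $\perf R_0\simeq\perf R_0'$.
\end{proposition}

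\begin{proof}
The two algebras have the same number $\mu$ of vertices, since this is the rank of
$K_0$. Let $X_j\in\perf R$ be the image of $e_jR'$, represented by a finitely generated
semi-free module. It is finite-dimensional in each degree, and satisfies
$\Ext^0(X_j,X_j)=\bC$ and $\Ext^1(X_j,X_j)=0$.

We first put a weight grading on $X=X_j$.
Let $D$ be the derivation of $R$ which multiplies an element by its weight.
Extend it to an operator $\nabla_0$ on $X$ that annihilates the generators.
Then $[d,\nabla_0]$ is a closed $R$-linear endomorphism of degree one, hence equal to
$[d,u]$ for an $R$-linear $u$. The chain map $\nabla=\nabla_0-u$ satisfies
$\nabla(xa)=\nabla(x)a+xD(a)$.
Its generalized eigenspaces therefore give a $\bC$-grading of $X$ compatible with the
weight grading of $R$. Each coset of $\bZ$ in $\bC$ gives a direct summand of $X$, and
exactly one of these is not acyclic. Replacing $X$ by this summand and subtracting a
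scalar from $\nabla$, we make $X$ an object of $\cG(R)$.

The endomorphism dg algebra $E$ of $\bigoplus_jX_j$ is now weight-graded.
Its graded minimal model is isomorphic to $R'$ as a dg algebra over $\bk$.
This gives a second grading on $R'$, that is, a cocharacter $\lambda$ of the group
$\Aut_\bk(R')$ of dg automorphisms. This group is linear algebraic, since $R'$ is
finitely generated and finite-dimensional in each degree.
Choose a maximal torus $T$ containing the conjugations by $\bk^\times$ and the action
defined by the original weights. After changing the isomorphism with the minimal
model, we may assume that $\lambda$ takes values in $T$.

We claim that the kernel of $\Lie T\to\HH^1(R')$ consists of the derivations $[a,-]$
with $a\in\bk$. Let $\delta$ be in the kernel. Then $\delta$ induces an inner
derivation $[a,-]$ of $H^*(R')$, with $a\in H^0(R')=\bk$. So $\delta'=\delta-[a,-]$ is
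a diagonalizable derivation which acts trivially on cohomology.
If $\delta'\ne0$, choose the generators of $R'$ to be eigenvectors, and let $v$ be one
of the largest degree among those with non-zero eigenvalue.
By minimality, $dv$ is a polynomial in generators of larger degree, which have
eigenvalue zero. It also has the same eigenvalue as $v$, so $dv=0$.
By minimality again, $v$ is not a boundary. This is a contradiction, and the claim
follows.

The original weight derivation is not of the form $[a,-]$, since it is non-zero on
loops. As $\dim\HH^1(R')\le1$, the $\lambda$-weight of an element of $e_jR'e_l$ of
original weight $w$ must be $cw+a_j-a_l$ for some constants $c$ and $a_j$.
Looking at a loop shows that $c\in\bZ$, and we can then choose $a_j\in\bZ$.
Shifting the weights of the $X_j$, we may assume $a_j=0$.
The weights of $H^*(E)$ are bounded below and have finite multiplicities, whereas
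$H^*(R')$ has infinitely many original weights. Hence $c\ge1$.

Let $B$ be the matrix with columns $[X_j]$, and put $\beta=\det B\in\bZ[q^{\pm1}]$.
Then $B^\dagger h(q)B=h'(q^c)$, where $h'$ is the matrix of $R'$. Hence
\begin{align}
 \beta(q^{-1})\beta(q)\det h'(q^c)^{-1}=\det h(q)^{-1}.
\end{align}
By \eqref{eq:hilbert}, the highest and lowest exponents differ by at least $c\mu$ on
the left, and by $\mu$ on the right. Therefore $c=1$, and $E$ is quasi-isomorphic to
$R'$ as a weight-graded dg algebra.

The $X_j\langle w\rangle$ split-generate $\cG(R)$, because a graded module which is
right orthogonal to all of them is right orthogonal to the $X_j$ in the ungraded
derived category, and hence acyclic.
We obtain $\cG(R')\simeq\cG(R)$. This takes $\cT(R')$ to $\cT(R)$, since a module has
finite-dimensional cohomology if and only if its total $\Ext$ from a generator of
$\perf R$ is finite-dimensional. Proposition \ref{pr:qgr} finishes the proof.
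\end{proof}

\section{Wrapped Fukaya category of the Milnor fiber of a stabilization}
\label{sc:wrap}

Fix $f$, with Milnor number $\mu$, and write $M_r=M_r(f)$. In this section we prove
the following.

\begin{theorem} \label{th:model}
For every sufficiently large $r$, there is an admissible algebra $R$ such that
\begin{align*}
 \cW(M_r)\simeq\perf R,\qquad \cF(f)\simeq\perf R_0,\qquad \dim\HH^1(R)\le1 .
\end{align*}
\end{theorem}

Theorem \ref{th:torelli} follows at once. Indeed, let $R$ and $R'$ be the algebras of
$f$ and $f'$, and apply Proposition \ref{pr:rigid} to $(R,R')$ and to $(R^\op,R')$.

\subsection{The Lefschetz fibration}

By \cite{Sei10}, adding a square to a Morsification takes a distinguished basis of
vanishing cycles to a distinguished basis, and preserves the directed
$A_\infty$-category up to quasi-isomorphism. In particular $\cF(f_r)\simeq\cF(f)$, and
we may assume $N\ge3$.

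Put $g=f_{r-1}$, which is a function of $n$ variables. Let $\wt g$ be its
Morsification obtained by stabilizing a fixed Morsification of $f$. We may write the
critical values as $b_1^2,\ldots,b_\mu^2$, where the $b_j$ lie in the open upper half
plane and have distinct arguments.
As in \cite{Sei10}, the Milnor fiber $M_r$ is modeled on $\{y^2=\wt g\}$, and $y$ is a
Lefschetz fibration with fiber $M_{r-1}$ and critical values $\pm b_j$.
Its monodromy at infinity is $\phi^2$, where $\phi$ is the monodromy of $g$.

Let $S_j$ be the matching sphere over the segment $[-b_j,b_j]$, and let $C_j$ be the
thimble over the ray $[1,\infty)\cdot b_j$.
The $S_j$ form a distinguished basis of vanishing cycles of $f_r$.
They satisfy $S_j\cap C_i=\emptyset$ for $i\ne j$, and $S_j$ meets $C_j$ transversally
at one point.

The part of $M_r$ over the lower half plane is identified, by squaring $y$, with the
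total space of $\wt g$, which is Liouville deformation equivalent to the standard ball.
Hence $M_r$ is obtained from the standard ball by attaching $\mu$ Weinstein handles
with cocores $C_j$. By \cite{CDGG,GPS24}, the $C_j$ generate $\cW(M_r)$.

\subsection{Wrapped Floer cohomology of the cocores}

\begin{lemma} \label{lm:connective}
For $r\gg0$, the $C_j$ can be graded so that $\bigoplus_{i,j}\HW^d(C_i,C_j)$ vanishes
for $d>0$ and is spanned by the identity morphisms for $d=0$.
\end{lemma}

\begin{proof}
Set $m=n-1$. Let $U_j\subset M_{r-1}$ be the vanishing cycle of $\wt g$ along the ray
$[1,\infty)\cdot b_j^2$. Number them so that $(U_1,\ldots,U_\mu)$ is a distinguished
basis. Then $\phi=\tau_1\cdots\tau_\mu$, where $\tau_j$ is the graded Dehn twist along
$U_j$. This basis is the stabilization of a fixed basis for $f$.
So there is a constant $c$, independent of $r$, and a choice of gradings such that
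$\HF^*(U_i,U_j)$ lies in degrees $[-c,-1]$ for $i<j$.
By Poincar\'e duality, it lies in degrees $[m+1,m+c]$ for $i>j$.

Apply $\tau_\mu,\ldots,\tau_1$ in this order to $U_i$, using the exact triangles
$\HF^*(U_l,X)\otimes U_l\to X\to\tau_lX$ of \cite{Sei08}.
For $l>i$, the object $\tau_lU_i$ is an extension of $U_i$ and shifts $U_l[s]$ with
$s\le-m$. Next, $\tau_iU_i\cong U_i[1-m]$.
Every other term to which $\tau_l$ is applied is a shift of some $U_j$ with $j>l$, and
$\tau_lU_j$ is an extension of $U_j$ and shifts $U_l[s]$ with $s\le c+1$.
It follows that $\phi U_i$ is an iterated extension of objects $U_j[s]$ with
$s\le c'-m$, where $c'=1+\mu(c+1)$.
By iteration, $\HF^*(\phi^{2k}U_i,U_j)$ lies in degrees at most
\begin{align} \label{eq:bound}
 2k(c'-m)+m+c .
\end{align}
This is negative for all $k\ge1$ once $m>2c'+c$.

The group $\HW^*(C_i,C_j)$ is the direct limit of the Floer cohomology groups obtained
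by winding the vanishing path of $C_i$ around the base, because this is a cofinal
wrapping (see \cite[Section 3]{MS} and \cite[Section 3]{GPS20}).
Each of these groups is computed by a spectral sequence whose first page is the sum of
the fiberwise Floer cohomology groups over the intersection points of the two paths
\cite[Proposition 4.1]{MS}. (It is stated there over $\bZ/2\bZ$, but the filtration
argument works over any field.) The terms are
\begin{itemize}
 \item a copy of $\bC$ in degree $0$, if $i=j$,
 \item $\HF^*(U_i,U_j)$, if $i<j$, and
 \item $\HF^*(\phi^{2k}U_i,U_j)$ with degrees lowered by $2k$, for $k\ge1$.
\end{itemize}
All terms but the first lie in negative degrees.
The identity of $C_j$ is non-zero since $\HF^*(C_j,S_j)\ne0$.
\end{proof}

\subsection{The weight grading}

Let $R=(T_\bk V,d)$ be the minimal model of the endomorphism algebra of
$\bigoplus_jC_j$, so that $\cW(M_r)\simeq\perf R$ with $C_j$ corresponding to $P_j$.
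Grade $S_j$ so that $\HF^*(C_j,S_j)$ lies in degree $0$. Then $S_j$ corresponds to
$\bk_j$, and
\begin{align} \label{eq:spheres}
 \Ext_R^*(\bk_j,\bk_l)\cong\HF^*(S_j,S_l),\qquad
 \Ext^*_R(\bk_j,P_i)\cong\HF^*(S_j,C_i).
\end{align}
Renumber the vertices so that $(S_1,\ldots,S_\mu)$ is a distinguished basis.
By \eqref{eq:ext}, \eqref{eq:spheres} and Poincar\'e duality, all the conditions for
admissibility hold, except possibly that $d$ preserves the weight.

The basis $(S_j)$ is also the stabilization of a fixed basis for $f$.
So there are integers $a_j$, and a constant $c$ independent of $r$, such that an arrow
$v\in e_jVe_l$ of weight $w\in\{0,1\}$ satisfies
\begin{align}
 |\deg v+nw-(a_j-a_l)|\le c .
\end{align}
A path of weight $w'$ contains at most $(w'+1)\mu$ arrows, since the arrows of weight
zero are directed. If such a path occurs in $dv$, then comparing degrees gives
\begin{align}
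 n|w'-w|\le c\mu(w'+1)+c+1 .
\end{align}
If $w'\ne w$, then $w'+1\le3|w'-w|$, and hence $n\le3c\mu+c+1$.
Thus $R$ is admissible for $r\gg0$.

The algebra $R_0$ is finite-dimensional and directed, so its simple modules form a full
exceptional collection in $\perf R_0$. By \eqref{eq:ext}, restriction along $R\to R_0$
identifies their $A_\infty$-category with the directed subcategory on
$(\bk_1,\ldots,\bk_\mu)$ in $\perf R$. The latter is the directed $A_\infty$-category of
$(S_1,\ldots,S_\mu)$. Hence $\perf R_0\simeq\cF(f_r)\simeq\cF(f)$.

\subsection{The first symplectic cohomology}

The closed-open map $\SH^*(M_r)\to\HH^*(\cW(M_r))$ is an isomorphism by
\cite{Gan,CDGG}. So the next lemma completes the proof of Theorem \ref{th:model}.

\begin{lemma}
If $r\ge3$, then $\dim\SH^1(M_r)\le1$.
\end{lemma}

\begin{proof}
We use two spectral sequences for the fixed point Floer cohomology
$\HF^*(\phi^l,+)$. We grade it so that $\HF^*(\mathrm{id},+)=H^*(M_{r-1})$, with the
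grading of $\phi$ trivial near infinity.

The first is McLean's spectral sequence for a Lefschetz fibration \cite{McL12}.
Applied to the fibration $y$, it gives
\begin{align} \label{eq:ss1}
 \dim\SH^d(M_r)\le\dim H^d(M_r)
 +\sum_{k\ge1}\left(\dim\HF^{d+2k}(\phi^{2k},+)+\dim\HF^{d+2k-1}(\phi^{2k},+)\right).
\end{align}

For the second, take a log resolution of $g$ which modifies only the origin, and for
which the multiplicities of $g$ along any two intersecting components add up to more
than $l$. Let $E_i$ be the exceptional divisors, with multiplicities $m_i$ and log
discrepancies $A_i$. Let $\wt E_i^\circ$ be the $m_i$-fold cover of the open stratum of
$E_i$ defined by $g$. By \cite[Theorem 1.2]{McL19}, in the form proved in \cite{FP},
\begin{align} \label{eq:ss2}
 \dim\HF^d(\phi^l,+)\le
 \sum_{i\,:\,m_i\mid l}\dim H_c^{\,d+2(l/m_i)(A_i-m_i)}(\wt E_i^\circ;\bZ/2\bZ).
\end{align}

Since $r\ge3$, we can write $g=uv+g_0(z_1,\ldots,z_{n-2})$.
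The divisor of $g\,z_1\cdots z_{n-2}$ is log canonical near the origin, by repeated
inversion of adjunction \cite{Kaw} starting from the node $uv=0$.
Each $z_j$ vanishes along each $E_i$, so that
\begin{align}
 A_i-m_i\ge n-2 .
\end{align}
As $\dim_\bC\wt E_i^\circ=n-1$, it follows from \eqref{eq:ss2} that
$\HF^d(\phi^l,+)=0$ for $d>2$.

For $d=l=2$, a divisor contributes only if $m_i=2$ and $A_i=n$.
The only divisor over a smooth point with log discrepancy $n$ is that of the blow-up
of the point. For this divisor, $\wt E_i^\circ$ is birational to the affine quadric on
which the quadratic part of $g$ equals $1$. This quadric is irreducible, so
$\dim\HF^2(\phi^2,+)\le1$.
Since $H^1(M_r)=0$, the lemma follows from \eqref{eq:ss1}.
\end{proof}

\begin{remark}
The degree conventions can be checked on the $A_1$-singularity, for which $M_r=T^*S^n$.
Here $\HF^*(\phi^2,+)$ lies in degrees $2$ and $3-n$, and the term $k=1$ of
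\eqref{eq:ss1} lies in degrees $1$, $0$, $2-n$ and $1-n$. For odd $n$, these are the
degrees of the first four classes coming from Reeb orbits in \cite[Section 5.2]{LU21}.
\end{remark}

\section{Ideal classes in the monodromy} \label{sc:ideal}

\subsection{The invariant}

Let $p\ge11$ be a prime, and let $G$ be a cyclic group of order $p$ with generator
$\gamma$. Put $\zeta=e^{2\pi i/p}$, $K=\bQ(\zeta)$ and $\Lambda=\bZ[\zeta,1/p]$.
For a finitely generated $\bZ[G]$-module $H$, we write
$H'=H\otimes_{\bZ[G]}\Lambda$, where $\gamma$ maps to $\zeta$.
This functor is exact, and kills modules with trivial action.
The prime above $p$ is principal, so $K_0(\Lambda)=\bZ\oplus\Cl(K)$.
Let $c(H)\in\Cl(K)$ be the second component of the class of $H'$.
It is additive in exact sequences, and $c(\fa)=[\fa]$ for an ideal $\fa$.
We write $\Cl(K)$ additively.

Homology and cohomology have integer coefficients in this section, and $\gamma$ acts on
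them by $\gamma_*$ and $(\gamma^{-1})^*$.
A projective variety $Y$ with a $G$-action has an equivariant triangulation, whose
cochain groups are sums of copies of $\bZ$ and $\bZ[G]$. Therefore
\begin{align} \label{eq:euler}
 \sum_i(-1)^ic(H^i(Y))=0 .
\end{align}

For an isolated singularity $f$ in five variables, let $\Sigma$ be the link of
\begin{align}
 W=\{z^p=f(x)\}\subset\bA^6,
\end{align}
with $\gamma$ acting by $z\mapsto\zeta z$. It is a $3$-connected $9$-manifold
\cite{Mil}. We define
\begin{align}
 \fs(f)=c(H^4(\Sigma))\in\Cl(K).
\end{align}

\begin{lemma} \label{lm:invariant}
If $\cF(f)\simeq\cF(f')$, then $\fs(f)=\fs(f')$.
If $\cF(f)^\op\simeq\cF(f')$, then $\overline{\fs(f)}=\fs(f')$.
\end{lemma}

\begin{proof}
The manifold $\Sigma$ is the $p$-fold cyclic cover of $S^9$ branched along the link of
$f$. Removing the ramification locus does not change $H^*(\Sigma)'$, by the Thom
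isomorphism. The complement is the mapping torus of the $p$-th power of the Milnor
monodromy. Let $T$ be the action of the monodromy on $H^4$ of the Milnor fiber.
The Wang sequence identifies $H^4(\Sigma)'$ with
$\ker(1+T+\cdots+T^{p-1})[1/p]$, with $\zeta$ acting by $T^{\pm1}$.
So $\fs(f)$ depends only on the conjugacy class of $T$ over $\bZ$, and is replaced by
its complex conjugate if $T$ is replaced by $T^{-1}$.

The Euler form of $\cF(f)$ on $K_0\cong\bZ^\mu$ is a Seifert matrix $L$ of $f$.
By the Picard--Lefschetz formula, $T$ is conjugate to $\pm(L^{-1}L^T)^{\pm1}$ or its
transpose \cite[Chapter 2]{AGV}. Here, as above, the choices depend only on
conventions and not on $f$.
Passing to the opposite category replaces $L$ by $L^T$, and hence $L^{-1}L^T$ by its
inverse.
\end{proof}

\subsection{Construction}

Let $A$ be an abelian variety of dimension $(p-1)/2$ with an action of $\bZ[\zeta]$,
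and let $\gamma$ act on it as $\zeta$. Then $H_1(A)$ is isomorphic to an ideal $\fa$ of
$\bZ[\zeta]$. We construct a singularity $f$ from $A$.

The action of $G$ on $A$ has finitely many fixed points. Let $Z_1\subset A/G$ be a
smooth three-dimensional complete intersection of very ample divisors missing their
images, and let $\wt Z_1\subset A$ be its preimage.
By the Lefschetz theorem, $H_i(\wt Z_1)\cong H_i(A)$ for $i\le2$.
In particular, $H^3(\wt Z_1)$ is torsion-free.

Project $Z_1$ birationally onto a hypersurface in $\bP^4$, and regard $\bP^4$ as the
exceptional divisor of the blow-up of $\bA^5$ at the origin.
Take an embedded resolution of this subvariety by blowing up smooth centers, so that
its strict transform $Z$ is smooth and has simple normal crossings with the exceptional
divisor. Then blow up $Z$.
We obtain a smooth variety $X_0$, projective over $\bA^5$ and isomorphic to it away
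from the origin. The fiber over the origin is a simple normal crossing divisor, and one
of its components is a $\bP^1$-bundle $Y\to Z$.

Since $Z$ is birational to $Z_1$, it has an \'etale $G$-cover $\wt Z$ birational to
$\wt Z_1$. The first homology and the torsion of $H^3$ are birational invariants of
smooth projective varieties \cite{AM}. Hence, for $\wt Y=Y\times_Z\wt Z$,
\begin{align} \label{eq:Z}
 H_1(\wt Z)\cong\fa,\qquad
 H^3(\wt Y)\cong H^3(\wt Z)\oplus H^1(\wt Z)\ \text{ is torsion-free}.
\end{align}
Let $\eta$ be the line bundle on $Y$, with a trivialization of $\eta^p$, such that
$\wt Y=\{v\in\eta\mid v^p=1\}$ and $\gamma$ acts by multiplication by $\zeta$.

Choose an effective divisor $\Gamma_0$ on $X_0$, whose support is the fiber over the
origin, such that $-\Gamma_0$ is ample. For $k\gg0$, Serre's theorems give the
following properties of $B=\cO(-k\Gamma_0-Y)$.
\begin{itemize}
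 \item $B$ is ample and globally generated, and $H^1(X_0,B^p)=0$.
 \item $H^1(Y,B^i\otimes\eta^{p-i})=0$ for $1\le i\le p-1$.
 \item $\cO_Y(-k\Gamma_0)\otimes\eta^{-1}$ is very ample.
\end{itemize}
Let $D\subset Y$ be a general member of the last linear system, and let
$\pi\colon X\to X_0$ be the blow-up of $D$, with exceptional divisor $E_D$.
The strict transform of $Y$ is isomorphic to $Y$, and we denote it by the same letter.
The reduced fiber $E\subset X$ over the origin has simple normal crossings.
Put $\cM=\cO_X(-k\pi^*\Gamma_0-E_D)\subset\cO_X$. Then
\begin{align} \label{eq:M}
 \cM\cong\pi^*B\otimes\cO_X(Y),\qquad \cM|_Y\cong\eta,\qquad
 \cO_X(Y)|_Y\cong\eta\otimes B^{-1}|_Y .
\end{align}

\begin{lemma} \label{lm:semiample}
The line bundle $\cM^p$ is globally generated, and $\cM$ has positive degree on every
irreducible curve in $E$ not contained in $Y$.
\end{lemma}

\begin{proof}
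The sheaf $\cM^p(-Y)$ is filtered by the subsheaves $\cM^p(-iY)$ for $1\le i\le p$.
The last of these is $\pi^*B^p$, and the successive quotients are
$B^i|_Y\otimes\eta^{p-i}$. Hence $H^1(X,\cM^p(-Y))=0$, and the nowhere vanishing
section of $\cM^p|_Y$ extends to $X$.
Away from $Y$, global generation follows from \eqref{eq:M}.

Let $C\subset E$ be an irreducible curve not contained in $Y$. Both $\pi^*B\cdot C$ and
$Y\cdot C$ are non-negative. If the first is zero, then $C$ is a fiber of $E_D\to D$,
and $Y\cdot C=1$.
\end{proof}

Let $s$ be a general member of a finite-dimensional space of sections generating
$\cM^p$. Its divisor $H$ is smooth and disjoint from $Y$, and $H+E$ has simple normal
crossings. Under the inclusion
\begin{align}
 H^0(X,\cM^p)\subset H^0(X,\cO_X)=\bC[x_1,\ldots,x_5],
\end{align}
the section $s$ is a polynomial $f$. It vanishes to order at least $p$ at the origin,
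and its divisor is smooth elsewhere. So $f$ has an isolated critical point at the
origin.

\subsection{Computation}

\begin{proposition} \label{pr:class}
The polynomial $f$ satisfies $\fs(f)=[\fa]$.
\end{proposition}

\begin{proof}
The variety $\wt X=\{v\in\cM\mid v^p=s\}$ is a smooth $G$-cover of $X$ branched along
$H$. The inclusion $\cM\subset\cO_X$ defines an equivariant proper morphism
$\wt X\to W$, which is an isomorphism away from the origin.
Its fiber over the origin is the preimage $\wt E$ of $E$.
By \eqref{eq:M}, the preimage of $Y$ is $\wt Y$, and its normal bundle is anti-ample.
Let $\wt H$ be the ramification divisor.

We first show that
\begin{align} \label{eq:affine}
 H^i(\wt E,\wt Y)'=0\quad\text{and}\quad H_i(\wt E,\wt Y)'=0\qquad\text{for }i\ge5.
\end{align}
Let $\wt E\to\overline E$ be the Stein factorization of the morphism from $\wt E$ to
projective space defined by $\cM^p$.
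By Lemma \ref{lm:semiample}, it contracts $\wt Y$ to a point and is injective
elsewhere. Hence $H^i(\wt E,\wt Y)'=H^i(\overline E)'$.
The image $\overline H$ of $\wt H\cap\wt E$ is the preimage of a hyperplane under a
finite morphism. So $\overline E\setminus\overline H$ is affine of dimension four, and
has no cohomology in degrees $\ge5$ \cite{Ham}.
Along $\wt H$, the space $\wt E$ is locally the product of $\wt H\cap\wt E$ and a disc
which is rotated by $G$. Therefore $G$ acts trivially on
$H^i(\overline E,\overline E\setminus\overline H)\cong H^{i-2}(\wt H\cap\wt E)$, and
$H^i(\overline E)'=H^i(\overline E\setminus\overline H)'$.
This proves the first half of \eqref{eq:affine}. The second half follows by the
universal coefficient theorem over $\bZ[1/p]$.

Let $U\subset\wt X$ be the preimage of a small closed ball around the origin.
It is a compact oriented $10$-manifold with boundary $\Sigma$, and it retracts onto
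$\wt E$. By \eqref{eq:affine} and Poincar\'e--Lefschetz duality,
\begin{align}
 H^i(U)'&\cong H^i(\wt Y)' &&\text{for }i\ge5, \label{eq:high}\\
 H^i(U,\Sigma)'&\cong H_{10-i}(\wt Y)'\cong H^{i-2}(\wt Y)' &&\text{for }i\le5.
\end{align}
Under these isomorphisms, the map $H^5(U,\Sigma)'\to H^5(U)'$ becomes the map
$H^3(\wt Y)'\to H^5(\wt Y)'$ given by the cup product with the first Chern class of the
normal bundle. This is injective, by the hard Lefschetz theorem and \eqref{eq:Z}.
Since $H^i(\Sigma)'=0$ for $i\le3$, the long exact sequence of $(U,\Sigma)$ gives
\begin{gather}
 H^i(U)'\cong H^{i-2}(\wt Y)'\quad\text{for }i\le3, \label{eq:low}\\
 0\to H^2(\wt Y)'\to H^4(U)'\to H^4(\Sigma)'\to0 . \label{eq:middle}
\end{gather}

Put $d_i=c(H^i(\wt Y))$. Substituting \eqref{eq:high}, \eqref{eq:low} and
\eqref{eq:middle} into \eqref{eq:euler} for $\wt E$, we obtain
\begin{align}
 d_0-d_1+d_2+\fs(f)+\sum_{i\ge5}(-1)^id_i=0 .
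\end{align}
Comparison with \eqref{eq:euler} for $\wt Y$ gives $\fs(f)=d_4-d_3$.

Finally, put $c_i=c(H^i(\wt Z))$, so that $d_i=c_i+c_{i-2}$ and $c_0=c_6=0$.
By \eqref{eq:euler} for $\wt Z$, Poincar\'e duality, and \eqref{eq:Z},
\[
 \fs(f)=c_4-c_3+c_2-c_1=c_5=c(H_1(\wt Z))=[\fa]. \qedhere
\]
\end{proof}

Every step of the construction is algebraic. If $A$ and the action of $\zeta$ are
defined over $\Qbar$, then all choices can be made over $\Qbar$. For
$\sigma\in\Gal(\Qbar/K)$, the conjugate choices produce $f^\sigma$ from $A^\sigma$, so
that
\begin{align} \label{eq:conjugate}
 \fs(f^\sigma)=c(H_1(A^\sigma)).
\end{align}

\section{Matrix factorizations and Galois conjugation} \label{sc:proofs}

\subsection{Duality for matrix factorizations}

Let $w$ be a section of a line bundle $\cL$ on $\cX$.
A matrix factorization is a sequence of vector bundles $(E^i)_{i\in\bZ}$ with
identifications $E^{i+2}=E^i\otimes\cL$, together with periodic maps
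$d\colon E^i\to E^{i+1}$ such that $d^2=w$.
The category $\mf(\cX,w)$ is the idempotent completion of the dg quotient by the
totalizations of short exact sequences. Allowing coherent sheaves in place of vector
bundles gives the same category \cite[Section 3]{BFK}.

Define $E^\vee$ by $(E^\vee)^i=(E^{-i})^\vee$, with the transposed differential. It is
again a factorization of $w$. Send a morphism $\psi$ of degree $k$ to
$(-1)^{k(k+1)/2}\psi^T$. This defines a contravariant dg equivalence, which preserves
the subcategory generated by totalizations of short exact sequences.
This proves \eqref{eq:selfdual}.

\subsection{Serre's abelian varieties}

Assume $p\equiv3\pmod 4$ and $p\ge11$. Then $K$ contains $F=\bQ(\sqrt{-p})$, the degree
$e=[K:F]=(p-1)/2$ is odd, and so is the class number $h_F$.

\begin{lemma} \label{lm:inject}
The map $\Cl(F)\to\Cl(K)$ is injective.
\end{lemma}

\begin{proof}
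Suppose $\fb\cO_K=(\beta)$. Taking norms shows that $\fb^e$ is principal.
Put $\rho=\beta/\bar\beta$. For $\tau\in\Gal(K/F)$, the element $u=\tau(\beta)/\beta$
is a unit, so $\tau(\rho)/\rho=u/\bar u$ is a root of unity by Kronecker's theorem.
Hence $\rho^{2p}\in F$, and $(\fb/\bar\fb)^{2p}$ is principal.
As $\fb\bar\fb$ is principal, so is $\fb^{4p}$. Now $\gcd(e,4p)=1$ shows that $\fb$ is
principal.
\end{proof}

For an ideal $\fb$ of $\cO_F$, the elliptic curve $\bC/\fb$ is defined over $\Qbar$,
together with its action of $\cO_F$.
The $\cO_F$-module $\cO_K=\cO_F[\zeta]$ is free of rank $e$. Following \cite{Ser}, put
\begin{align}
 A_\fb=(\bC/\fb)\otimes_{\cO_F}\cO_K\cong(\bC/\fb)^e .
\end{align}
Then $\zeta$ acts on $A_\fb$ by a matrix with entries in $\cO_F$, and
$H_1(A_\fb)\cong\fb\cO_K$.

\subsection{Proof of Theorem \ref{th:main}}

Take $p=23$, so that $h_F=3$, and let $\fb$ be a non-principal ideal.
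Let $f$ be the polynomial constructed from $A_\fb$ over $\Qbar$.
By Proposition \ref{pr:class} and Lemma \ref{lm:inject}, the class
$\fs(f)=[\fb\cO_K]$ has order three.
Since $\fb\bar\fb$ is principal, one has $\overline{\fs(f)}=-\fs(f)\ne\fs(f)$.
Lemma \ref{lm:invariant} shows that $\cF(f)^\op\not\simeq\cF(f)$.
Theorem \ref{th:torelli} with $f'=f$ then gives
\begin{align}
 \cW(M_r(f))^\op\not\simeq\cW(M_r(f))
\end{align}
for all $r\gg0$. By \eqref{eq:selfdual}, neither category is of the form
$\mf(\cX,w)$. \qed

\begin{remark}
The only property of $\mf(\cX,w)$ used here is self-duality. The same singularity
therefore has no mirror of the form $\perf X$ or $D^b\operatorname{coh}X$, where $X$ is
a separated scheme of finite type with arbitrary singularities.
It also follows that the Milnor fiber of $f_r$ is not Liouville deformation equivalent
to the domain obtained from it by reversing the sign of the Liouville form.
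\end{remark}

\subsection{Proofs of Theorem \ref{th:galois} and Corollary \ref{cr:recipe}}

By Heilbronn's theorem, $h_F$ tends to infinity with $p$, so we can choose $p$ with
$h_F\ge t$. Let $f$ be constructed over $\Qbar$ from $A_{\cO_F}$.

The Galois group of the Hilbert class field $F'$ over $F$ acts simply transitively on
the curves $\bC/\fb$ for $[\fb]\in\Cl(F)$ \cite[Chapter II]{Sil}.
Complex conjugation acts on $\Gal(F'/F)\cong\Cl(F)$ by inversion, and $h_F$ is odd, so
$F'\cap\bQ^{\mathrm{ab}}=F$.
Hence, for each class $[\fb]$, there is $\sigma\in\Gal(\Qbar/\bQ^{\mathrm{ab}})$ such
that $A_{\cO_F}^\sigma\cong A_\fb$, compatibly with the action of $\zeta$.
By \eqref{eq:conjugate}, one has $\fs(f^\sigma)=[\fb\cO_K]$, and these $h_F$ classes
are distinct by Lemma \ref{lm:inject}.
By Lemma \ref{lm:invariant}, the corresponding categories $\cF(f^\sigma)$ are pairwise
inequivalent. Theorem \ref{th:torelli}, applied to each of the finitely many pairs,
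proves Theorem \ref{th:galois}.

For Corollary \ref{cr:recipe}, choose $f$, $r$ and $\sigma$ with
$\cW(M_r(f^\sigma))\not\simeq\cW(M_r(f))$, and extend $\sigma$ to an automorphism of
$\bC$. The endomorphism algebra of the cocores is defined over $\bZ$, so the category
$\cW(M_r(f))$ is quasi-equivalent to its own conjugate by $\sigma$.
If $\cB(F)\simeq\cW(M_0(F))$ held for both $F=f_r$ and $F=f_r^\sigma$, we would obtain
\[
 \cW(M_r(f^\sigma))\simeq\cB(f_r^\sigma)\simeq\cB(f_r)^\sigma
 \simeq\cW(M_r(f))^\sigma\simeq\cW(M_r(f)),
\]
which is a contradiction. \qed

\end{document}
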